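\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}{Example}[section]
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\g{{\mathfrak g}}
\def\slt{{\mathfrak{sl}_2}}
\def\OO{{\mathcal O}}
\def\F{{\mathcal F}}
\def\HH{{\mathcal H}}
\def\LL{{\mathcal L}}
\def\PP{{\mathbf P}}
\def\tX{{\widetilde X}}
\def\tU{{\widetilde U}}
\let\ka\kappa
\let\la\lambda
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Monodromy of KZ differential equations modulo $p$]
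{Monodromy of KZ differential equations\\ modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Kohno--Drinfeld theorem in characteristic $p$. Let $\g$ be any simple Lie algebra, let $p$ be large, and let the parameter of the KZ equations be a $p$-adic integer with small digits. Then the fundamental solution can be reduced modulo $p$, and the Galois group of the reduction is given by the $R$-matrix representation of the pure braid group. This representation is taken over a finite field if the parameter is rational, and over $\FF_p(v)$ if it is irrational.
\end{abstract}

\maketitle

{\it Keywords}: KZ differential equations; $p$-hypergeometric solutions; quantum groups; tame fundamental group.

{\it 2020 Mathematics Subject Classification}: 32G34 (17B37, 14F30, 12H05)

{\small\tableofcontents}

\section{Introduction}

Over the complex numbers, the KZ equations \cite{KZ} have two basic properties. They are solved by multidimensional hypergeometric integrals \cite{SV1}, and their monodromy is given by $R$-matrices of quantum groups \cite{Ko,Dr}. Schechtman and Varchenko \cite{SV2} carried the first property to characteristic $p$. They replaced integration by the extraction of Taylor coefficients and obtained polynomial solutions modulo $p$, now called $p$-hypergeometric solutions.

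A polynomial has no monodromy, so the second property may seem to be lost modulo $p$. We show that it is not. In a range of parameters, the $p$-hypergeometric solutions form invertible matrices. An infinite product of these matrices is the reduction modulo $p$ of the Taylor series of the fundamental solution. This product has a Galois group, and the Galois group is given by the quantum group in characteristic $p$.

The rest of the introduction contains the statements and examples. The proofs occupy Sections \ref{2}--\ref{5}.

\subsection{Case of field $\C$}

Let $\g$ be a simple Lie algebra. Normalize the invariant form so that $(\alpha,\alpha)=2$ for short roots, and let $\Omega\in\g\otimes\g$ be the Casimir element. Fix dominant integral weights $\la_1,\dots,\la_n,\nu$, where $n\geq2$. Let $L=L_{\la_1}\otimes\dots\otimes L_{\la_n}$ be the tensor product of the irreducible modules, and put
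\[
V=(L/\mathfrak n_-L)[\nu]\ \cong\ \Sing L[\nu],\qquad r=\dim V .
\]
We assume that $r>0$ and write $\la_1+\dots+\la_n-\nu=\beta_1+\dots+\beta_k$, where the $\beta_a$ are simple roots and $k\geq1$. Fix a basis of $V$ defined over $\Q$.

Let $S$ be the configuration space of $n$ distinct points $z=(z_1,\dots,z_n)$ of the affine line, viewed as a scheme over $\Z$. The KZ equations with parameter $h=1/\ka$ are
\begin{equation}\label{KZ}
\frac{\partial I}{\partial z_i}=h\,H_i(z)\,I,\qquad
H_i(z)=\sum_{j\ne i}\frac{\Omega^{(i,j)}-(\la_i,\la_j)}{z_i-z_j},\qquad i=1,\dots,n,
\end{equation}
where $I(z)$ takes values in $V$. The scalars $(\la_i,\la_j)$ only remove an elementary factor from the solutions.

Put $z^0=(1,\dots,n)$ and $x=z-z^0$. Let $Y_h(z)$ be the {\it fundamental solution}, that is, the $r\times r$ matrix solution with $Y_h(z^0)=1$. Its entries lie in $\Q[h][[x]]$. For $h\in\C$, denote by $\mu_h$ the monodromy representation of the pure braid group $PB_n=\pi_1(S(\C),z^0)$.

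The group $PB_n$ also acts by $R$-matrices on the corresponding space of singular vectors for the quantum group $U_v(\g)$. We normalize the $R$-matrices to fix products of highest weight vectors. A basis of singular vectors of Lusztig's lattice gives a homomorphism
\[
\rho_v:\ PB_n\to GL_r(\Z[v,v^{-1}]),
\]
which can be specialized at any nonzero element $v$ of any field.

\begin{thm}[\cite{Ko,Dr}]\label{thm KD}
For generic $h\in\C$, the representation $\mu_h$ is isomorphic to $\rho_v$ with $v=e^{\pi ih}$.
\end{thm}

\subsection{Case of field $\FF_p$}

Let $\theta$ be the highest root and $g^\vee$ the dual Coxeter number. The {\it level} of a weight $\la$ is $\langle\la,\theta^\vee\rangle$. For a positive integer $\ell$ put
\[
\ka_\ell=\tfrac12(\theta,\theta)(\ell+g^\vee).
\]
Define $\delta=1/\ka_\ell$, where $\ell$ is the sum of the levels of $\la_1,\dots,\la_n$. For $\g=\slt$, whose weights we identify with integers, we use the larger number $\delta=1/(\nu+k+1)$.

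Let $p$ be a prime. An integer $d$ is an {\it admissible digit} if $0\leq d<\delta(p-1)$. A $p$-adic integer
\[
h=d_0+d_1p+d_2p^2+\cdots
\]
is {\it admissible} if all its digits are admissible. For example, if $\ka>1/\delta$ is an integer and $p\equiv1\pmod\ka$, then $h=-1/\ka$ is admissible: all its digits equal $(p-1)/\ka$. For large $p$ there are uncountably many admissible $h$.

Theorems \ref{thm red}, \ref{thm rat} and \ref{thm irr} hold for all primes $p\geq p_0$. The number $p_0$ depends on $\g$, the weights and the basis of $V$, but not on $h$.

\begin{thm}\label{thm red}
For every admissible digit $d$ there is a matrix $A_d(z)\in GL_r(\FF_p[S])$ with the following properties. Its columns are linear combinations, over $\FF_p(z_1^p,\dots,z_n^p)$, of $p$-hypergeometric solutions with parameter $d$. For every admissible $h$, the series $Y_h$ has coefficients in $\Z_p$, and its reduction modulo $p$ is
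\begin{equation}\label{prod}
\bar Y_h(z)=\lim_{s\to\infty}A^{[s]}(z)\,A^{[s]}(z^0)^{-1},\qquad
A^{[s]}(z)=A_{d_0}(z)A_{d_1}(z^p)\cdots A_{d_{s-1}}(z^{p^{s-1}}).
\end{equation}
\end{thm}

Here $z^p=(z_1^p,\dots,z_n^p)$, and the limit is taken in $\FF_p[[x]]$. The matrices $A_d$ are defined by formula \eqref{Ad}.

\subsection{Relation of solutions modulo $p$ to quantum groups}\label{sec1.3}

Let $\FF$ be an algebraic closure of $\FF_p$ and $\OO$ its ring of Witt vectors. Identify an algebraic closure of $\OO[1/p]$ with $\C$. A complex root of unity of order prime to $p$ then has a reduction in $\FF$.

The scheme $S$ has a smooth compactification over $\Z$ whose boundary is a relative normal crossing divisor. Hence $\pi_1(S_\OO)$ is the tame fundamental group of $S_\FF$, and the specialization homomorphism
\[
\spe:\ PB_n\to\pi_1(S_\OO)=\pi_1^{\rm tame}(S_\FF)
\]
has dense image, see \cite[Exp.~XIII]{SGA1}, \cite[Appendix A]{LO}.

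An admissible $h$ is a rational number in $(-1,0)$ if and only if its digits are periodic and not all zero. For a vector or matrix $y$, let $y^{(q)}$ be its entrywise $q$-th power.

\begin{thm}\label{thm rat}
Let $h\in(-1,0)$ be an admissible rational number whose digits have period $f$. Put $q=p^f$, and let $\bar v\in\FF$ be the reduction of $e^{\pi ih}$.
\begin{enumerate}
\item[(i)] The entries of $\bar Y_h$ generate a finite Galois extension of $\FF(z)$. It is the splitting field of the system
\begin{equation}\label{Lang}
y=A^{[f]}(z)\,y^{(q)} .
\end{equation}
This extension is unramified over $S_\FF$ and tamely ramified at the boundary. Thus the formula $\sigma(\bar Y_h)=\bar Y_h\,\bar\mu_h(\sigma)$ defines a representation $\bar\mu_h$ of $\pi_1^{\rm tame}(S_\FF)$.
\item[(ii)] The representation $\bar\mu_h\circ\spe$ is the reduction modulo $p$ of an invariant $\OO$-lattice in the complex monodromy representation $\mu_h$.
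\item[(iii)] The representations $\bar\mu_h\circ\spe$ and $\rho_{\bar v}$ have the same composition factors. If $\Delta(\bar v)\neq0$, they are isomorphic, and therefore
\[
\operatorname{Gal}\big(\FF(z,\bar Y_h)/\FF(z)\big)\ \cong\ \rho_{\bar v}(PB_n).
\]
Here $\Delta\in\Z[v]$ is a nonzero polynomial independent of $p$ and $h$.
\end{enumerate}
\end{thm}

\begin{exmp}\label{ex1}
Let $\g=\slt$, $\la_1=\dots=\la_n=1$ and $k=1$, so that $\delta=1/n$. The space $V$ is spanned by vectors $e_1,\dots,e_n$ with sum zero, and
\[
A_d(z)\,e_j=\Res_{t=z_j}\ \prod_{i=1}^n(t-z_i)^{-d}\ \sum_{i=1}^n\frac{e_i\,dt}{t-z_i}.
\]
The representation $\rho_v$ is the reduced Burau representation.

For $n=2$ we get $A_d=(-1)^d\binom{2d}d(z_2-z_1)^{-2d}$ and $Y_h=(z_2-z_1)^{-2h}$. If $h=d/(1-p)$, then $\bar Y_h^{\,p-1}=(z_2-z_1)^{2d}$. A generator of $PB_2$ multiplies this radical by $\bar v^{-4}$, which is the eigenvalue of the square of the braiding on the singular vector.
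\end{exmp}

For irrational $h$ the series $\bar Y_h$ need not be algebraic, and its Galois group is an algebraic group. Let $\tau$ be an algebraic representation of $GL_r$ over $\FF$. Call a subspace $\Lambda$ of $\tau$ {\it $h$-rational} if the span of $\tau(\bar Y_h)\Lambda$ over the fraction field of $\FF[[x]]$ is defined over $\FF(z)$. Let
\[
G_h\subset GL_r(\FF)
\]
be the group of elements that preserve all $h$-rational subspaces of all $\tau$. This is the Tannakian description of the iterative differential Galois group of $\bar Y_h$, see \cite{MP,dS}. In the situation of Theorem \ref{thm rat}, Galois descent shows that $\Lambda$ is $h$-rational if and only if it is invariant under the image of $\bar\mu_h$. In that case $G_h$ is this image.

\begin{thm}\label{thm irr}
Let $h\in\Z_p$ be admissible and irrational, and let $K$ be an algebraic closure of the field of rational functions $\FF(v)$. Then $G_h$ is conjugate over $K$ to the Zariski closure of $\rho_v(PB_n)$ in $GL_r(K)$.
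\end{thm}

Thus, as over $\C$, a rational parameter corresponds to a root of unity and an irrational parameter to a generic $v$.

\subsection{Resonances over $\C$ and $\FF_p$}

Assume that $\la_1,\dots,\la_n,\nu$ have levels at most $\ell$. The {\it space of conformal blocks} $B_\ell(z)\subset V^*$ consists of the functionals that vanish on the image of
\[
\big(z_1f_\theta^{(1)}+\dots+z_nf_\theta^{(n)}\big)^{\ell-\langle\nu,\theta^\vee\rangle+1},
\]
where $f_\theta$ is a root vector of weight $-\theta$. These spaces form a subbundle, which is invariant under the KZ connection on $V^*$ with $\ka=\ka_\ell$, see \cite{FSV}. If $\ell$ is the sum of the levels of the $\la_i$, then $B_\ell(z)=V^*$ for weight reasons. In the next theorem $\ell$ may be small.

\begin{thm}\label{thm cb}
Let $p\equiv1\pmod{\ka_\ell}$.
\begin{enumerate}
\item[(i)] The monodromy representation of the conformal blocks of level $\ell$ is defined over $\Q_p$ and factors through a continuous representation of $\pi_1^{\rm tame}(S_\FF)$.
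\item[(ii)] Fix a frame of $B_\ell$ near $z^0$ defined over $\Q$. For all but finitely many such $p$, the fundamental solution of the KZ equations on $B_\ell$ has $p$-integral Taylor coefficients. Its reduction is algebraic over $\FF(z)$, and the monodromy of the reduction is the reduction of an invariant lattice in the representation of part {\rm(i)}.
\end{enumerate}
\end{thm}

\begin{rem}
Some restriction on the digits is necessary. In Example \ref{ex1}, let $p>n$ and $p/n<d_0<p-p/n$. By \cite{VV}, the KZ equations then have fewer than $r$ independent solutions modulo $p$, so $Y_h$ has no reduction. We do not determine all $h$ for which the reduction exists. In particular, the case $p\equiv-1\pmod{\ka_\ell}$ is not treated.

We give no explicit value of $p_0$ in general. For $\g=\slt$ and an integral basis of $V$, Theorems \ref{thm red} and \ref{thm rat} hold for all odd $p\geq n$, see Section \ref{sec sl2}.
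\end{rem}

\subsection{Earlier results}

For one-dimensional integrals, Varchenko and Vologodsky \cite{VV} found all solutions modulo $p$, and Varchenko \cite{V2} computed the determinant of the $p$-hypergeometric solutions when they form a basis. Varchenko \cite{V1} and Slinkin and Varchenko \cite{SlV} expressed the reduction of one distinguished complex solution through iterated Hasse--Witt matrices. Formula \eqref{prod} is of the same kind, and its proof uses the solutions modulo $p^s$ introduced in \cite{V3}. Galois groups of reductions of hypergeometric series were studied by van der Put \cite{P} for $p$-adic parameters and by Caruso, F\"urnsinn and Vargas-Montoya \cite{CFV} for rational parameters. We know of no earlier result that relates solutions of the KZ equations modulo $p$ to $R$-matrix monodromy.

Our proof relies on the Hodge theory of the KZ equations, due to Ramadas, Looijenga, Belkale, Brosnan, Fakhruddin and Mukhopadhyay, and on the crystalline comparison theorem. The link between systems such as \eqref{Lang} and \'etale cohomology is classical, see \cite{Ka}. The idea of approximating a stratified bundle by Frobenius periodic ones, used in Section \ref{4}, comes from Esnault and Mehta \cite{EM}.

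\subsection{Exposition of material}

In Section \ref{2} we show that the hypergeometric forms give all regular forms of a certain symmetry type on a Kummer cover, both over $\C$ and in characteristic $p$. In Section \ref{3} we construct the matrices $A_d$ and prove Theorems \ref{thm red} and \ref{thm rat}. Theorem \ref{thm irr} is proved in Section \ref{4}, and Theorem \ref{thm cb} in Section \ref{5}.

\section{Hypergeometric differential forms}\label{2}

\subsection{Master function and weight function}

Let $t=(t_1,\dots,t_k)$ and $dt=dt_1\wedge\dots\wedge dt_k$. Put
\[
\Pi(t,z)=\prod_{a<b}(t_a-t_b)\prod_{a,i}(t_a-z_i),
\]
and let $U\subset\mathbb A^k\times S$ be the open set $\Pi\neq0$. Let $\Sigma$ be the group of permutations of $t_1,\dots,t_k$ that preserve the map $a\mapsto\beta_a$.

Choose integers $c_{ab}$, depending only on the ordered pair of roots $\beta_a,\beta_b$, such that $c_{ab}+c_{ba}=(\beta_a,\beta_b)$. The {\it master function}
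\[
\Phi(t,z)=\prod_{a\neq b}(t_a-t_b)^{c_{ab}}\prod_{a,i}(t_a-z_i)^{-(\beta_a,\la_i)}
\]
is a $\Sigma$-invariant invertible function on $U$.

Let $u_i\in L_{\la_i}$ be a highest weight vector. For a sequence $J=(a_1,\dots,a_j)$ of distinct indices put
\[
w_i(J)=\frac{f_{\beta_{a_1}}\cdots f_{\beta_{a_j}}u_i}{(t_{a_1}-t_{a_2})\cdots(t_{a_{j-1}}-t_{a_j})(t_{a_j}-z_i)},\qquad w_i(\emptyset)=u_i .
\]
The {\it weight function} $W(t,z)$ is the image in $V$ of $\sum w_1(J_1)\otimes\dots\otimes w_n(J_n)$, where the sum is over all ways to arrange $1,\dots,k$ into $n$ sequences. It is $\Sigma$-invariant. For fixed $z$, the form $W\,dt$ is a combination, with constant coefficients, of products of the forms $d\log(t_a-t_b)$ and $d\log(t_a-z_i)$.

\begin{thm}[\cite{SV1}]\label{thm SV}
For every $z\in S(\C)$, the $r$ coordinates of $W(t,z)$ are linearly independent. There are $V$-valued regular functions $R_{i,a}$ on $U_\Q$ such that, for all $h$,
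\begin{equation}\label{coh}
\Big(\frac\partial{\partial z_i}-hH_i\Big)(\Phi^hW)=\sum_{a=1}^k\frac\partial{\partial t_a}(\Phi^hR_{i,a}).
\end{equation}
\end{thm}

\subsection{A Kummer cover}

Let $X\to S$ be the pullback of $\overline M_{0,n+k+1}\to\overline M_{0,n+1}$ under the map $z\mapsto(z_1,\dots,z_n,\infty)$. It is smooth and projective, and $X-U$ is a relative normal crossing divisor. The components of this divisor correspond to groups of variables $t_a$ that collide with each other, with a point $z_i$, or with $\infty$.

Fix a positive integer $N$, and work over a ring that contains $1/N$ and the $N$-th roots of unity. Let $\tU\to U$ be the \'etale cover obtained by adjoining an $N$-th root of each of the functions
\begin{equation}\label{fns}
t_a-t_b\quad(a\neq b),\qquad t_a-z_i .
\end{equation}
Let $\tX$ be the normalization of $X$ in $\tU$. It may be disconnected. The deck transformations and $\Sigma$ generate a finite group $\Gamma$ acting on $\tX$. Every prime that divides $|\Gamma|$ divides $N\cdot k!$.

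\begin{lem}
The map $\tX\to S$ is smooth and projective, and $\tX-\tU$ is a relative normal crossing divisor.
\end{lem}

\begin{proof}
Let $R$ be a strict henselization of $X$ at a point, and let $\varepsilon_1,\dots,\varepsilon_m$ be equations of the boundary components through this point. Each function \eqref{fns} is a unit times a Laurent monomial in the $\varepsilon_j$. Conversely, each $\varepsilon_j$ may be taken to be a cross-ratio of four marked points, so it is a unit times a Laurent monomial in the functions \eqref{fns}. Units of $R$ are $N$-th powers. Hence over $R$ the scheme $\tX$ is a disjoint union of copies of $\operatorname{Spec}R[\varepsilon_1^{1/N},\dots,\varepsilon_m^{1/N}]$.
\end{proof}

For $h\in\frac1N\Z$, the power $\Phi^h$ is a $\Sigma$-invariant function on $\tU$. Let $\chi_h$ be the character by which $\Gamma$ acts on $\Phi^hdt$. It depends only on $h$ modulo $\Z$, and $\chi_h^m=\chi_{mh}$ for odd $m$. A subscript $h$ on a cohomology group denotes the $\chi_h$-eigenspace.

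For a geometric point $z$ of $S$ put
\[
\F_h(z)=H^0(\tX_z,\Omega^k)_h .
\]
This space consists of the forms $\Phi^h\omega$, where $\omega$ is a $\Sigma$-skew-symmetric regular $k$-form on $U_z$ such that
\begin{equation}\label{L2}
\ord_D\omega+1+h\ord_D\Phi>0
\end{equation}
for every component $D$ of $X_z-U_z$. In other words, $\omega$ is a skew-symmetric section over $X_z$ of the line bundle
\[
\mathcal K_h=\Omega^k_{X/S}\Big(\sum_D\lceil h\ord_D\Phi\rceil\,D\Big).
\]
This description does not involve $N$.

\subsection{Regular forms over $\C$}

For $z\in S(\C)$ put
\[
P_h(z)=\operatorname{Im}\big(H^k_c(\tU_z,\C)_h\to H^k(\tU_z,\C)_h\big).
\]
These spaces form a local system, which does not depend on $N$. The local system $P_{-h}$ is both dual and complex conjugate to $P_h$.

The space $P_h(z)$ is a subquotient of $H^k(\tX_z,\C)_h$. By \cite{De}, the image of $H_c^k(\tU_z)$ in $H^k(\tX_z)$ is the kernel of restriction to the boundary components, and the kernel of $H^k(\tX_z)\to H^k(\tU_z)$ is the sum of the images of their Gysin maps. Hence $P_h(z)$ has the same Hodge components of types $(k,0)$ and $(0,k)$ as $H^k(\tX_z,\C)_h$. In particular, $\F_h(z)$ embeds in $P_h(z)$.

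\begin{thm}\label{thm known}
\begin{enumerate}
\item[(a)] {\rm(\cite{Lo,BBM,BFM})} For every rational $h\neq0$ we have $\dim P_h(z)\leq r$.
\item[(b)] {\rm(\cite{R,B,BF})} Let the weights have levels at most $\ell$, and let $h=-1/\ka_\ell$. Then $\psi\mapsto\Phi^h\psi(W)\,dt$ maps $B_\ell(z)$ into $\F_h(z)$ and induces an isomorphism $B_\ell(z)\to P_h(z)$.
\end{enumerate}
\end{thm}

For (a), the cited papers identify $V^*$ with the image of a map of twisted cohomology groups through which the map $H^k_c\to H^k$ factors. The papers \cite{Lo,BBM,R,B} treat $\nu=0$. For arbitrary $\nu$ see \cite[Section 4]{BF} and \cite{BFM}.

\begin{lem}\label{lem C}
Let $h\in(-\delta,0)$ be rational. Then the coordinates of $\Phi^hW\,dt$ form a basis of $\F_h(z)$, and $\F_h(z)=P_h(z)$. The local system $P_{-h}$ has Hodge type $(0,k)$. It is unitary, and its monodromy representation is $\mu_h$.
\end{lem}

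\begin{proof}
Let $\omega$ be a coordinate of $W\,dt$. The left-hand side of \eqref{L2} is an affine function of $h$. It is nonnegative at $h=0$, since $\omega$ is logarithmic. It is positive at $h=-\delta$ by Theorem \ref{thm known}(b). Hence it is positive on $(-\delta,0)$. For $\slt$ and its larger $\delta$, the inequality is checked in Section \ref{sec sl2}.

Thus $r\leq\dim\F_h(z)\leq\dim P_h(z)\leq r$. This proves the first assertion and gives the Hodge type. The intersection form defines a flat definite Hermitian form on $P_h$. By \eqref{coh}, pairing with $\Phi^hW\,dt$ identifies the flat sections of $P_h^*=P_{-h}$ with the solutions of \eqref{KZ}.
\end{proof}

\subsection{Regular forms in characteristic $p$}

\begin{lem}\label{lem p}
For all sufficiently large $p$ the following holds. If $h\in(-\delta,0)$ is rational with denominator prime to $p$, and $z$ is a geometric point of $S$ in characteristic $p$, then the coordinates of $\Phi^hW\,dt$ form a basis of $\F_h(z)$.
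\end{lem}

\begin{proof}
Only finitely many line bundles $\mathcal K_h$ occur for $h\in(-\delta,0)$, so we may fix one. Choose $M$, divisible by $k!$, such that the coordinates of $W\,dt$ are sections of $\mathcal K_h$ over $\Z[1/M]$. Consider the set of points $z$ of $S_{\Z[1/M]}$ at which these sections are linearly dependent, or at which the skew-symmetric part of $H^0(X_z,\mathcal K_h)$ has dimension greater than $r$. This set is closed by semicontinuity, and it misses $S_\Q$ by Lemma \ref{lem C}. Hence it lies over finitely many primes.
\end{proof}

We choose $p_0$ so that every prime $p\geq p_0$ satisfies the following conditions:
\begin{itemize}
\item $p$ is odd, $p>k$ and $p\geq n$;
\item $H_i$, $W$ and $R_{i,a}$ have $p$-integral coefficients;
\item the conclusion of Lemma \ref{lem p} holds.
\end{itemize}
For Theorem \ref{thm irr} we also require $\Delta\not\equiv0\pmod p$.

\subsection{The case of $\slt$}\label{sec sl2}

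Let $\g=\slt$ and $0<-h<1/(\nu+k+1)$. Choose a basis of the image in $V$ of the standard lattice of $L[\nu]$. The function $W$ is the image of the weight function $\sum_JW_J\,f_Ju$ of \cite[Section 2.3]{SV2}, where $J=(j_1,\dots,j_n)$ and $u=u_1\otimes\dots\otimes u_n$. The functions $R_{i,a}$ have integer coefficients, see \cite[Section 2.4]{SV2}.

Let $\omega$ be a coordinate of $W\,dt$, and let $D$ be a divisor on which $j$ variables collide. Then
\[
\begin{array}{l|c|c}
\text{place of collision}&\ \ord_D\omega+1\ &\ord_D\Phi\\ \hline
\text{a moving point},\ j\geq2&\geq j-1&j(j-1)\\
z_i&\geq\max(0,j-\la_i)&\ j(j-1-\la_i)\\
\infty&\geq j&j(\nu+j+1)
\end{array}
\]
and \eqref{L2} holds in each case.

If a nonzero admissible digit exists, then $p>\nu+k+1$. We prove Lemma \ref{lem p} for all such $p$. Suppose that $G(t)\,dt$ satisfies \eqref{L2}, where $G$ is symmetric. Since $V\neq0$, we have $\la_i\leq\nu+k$. Therefore $G$ has no poles on the diagonals, has at most simple poles at $t_a=z_i$, and is $O(t_a^{-2})$ at infinity. Hence $G=\sum\psi_JW_J$, with the sum over all $J$ such that $j_1+\dots+j_n=k$.

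Condition \eqref{L2} for $\la_i+1$ variables colliding at $z_i$ gives $\psi_J=0$ if $j_i>\la_i$. Thus $\psi$ is a functional on $L[\nu]$. The condition at infinity says that $\psi$ vanishes on $fL[\nu+2]$. In characteristic zero, the eigenvalues of $ef$ on $L[\nu+2]$ are among the numbers $j(\nu+j+1)$, $1\leq j\leq k$. They are prime to $p$, so $f$ remains injective modulo $p$. Hence the functionals $\psi$ are exactly the functionals on the reduction of $V$, as required.

\section{KZ equations over $\FF_p$ with rational parameter}\label{3}

In this section $p\geq p_0$.

\subsection{Matrices of $p$-hypergeometric solutions}

For a polynomial $F$ in $t$ over $\FF_p(z)$ put
\[
CF=\sum_{l_1,\dots,l_k\geq0}\big(\text{coefficient of }t_1^{pl_1+p-1}\cdots t_k^{pl_k+p-1}\text{ in }F\big)\,t_1^{l_1}\cdots t_k^{l_k}.
\]
Extend $C$ to $\FF_p(t,z)$ by the rule $C(G^pF)=G(t,z^p)\,CF$.

Let $z$ be a point over an algebraically closed field of characteristic $p$. The Cartier operator $\mathcal C$ acts on a form $F\,dt$ by applying $C$ and then taking $p$-th roots of the coefficients. It also acts on rational $k$-forms on $\tX_z$. It preserves regular forms, commutes with $\Gamma$, and satisfies $\mathcal C(G^p\omega)=G\,\mathcal C\omega$.

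\begin{lem}
For every admissible digit $d$ there is a unique matrix $A_d(z)$ with entries in $\FF_p[S]$ such that
\begin{equation}\label{Ad}
C(\Phi^dW)=A_d(z)\,W(t,z^p).
\end{equation}
\end{lem}

\begin{proof}
Products of forms $d\log$ are fixed by $\mathcal C$, so $A_0=1$. Let $d>0$. Put $N=p-1$ and $h=d/(1-p)\in(-\delta,0)$. Since $h=d+ph$, we have
\[
\mathcal C(\Phi^hW\,dt)=\Phi^h\,\mathcal C(\Phi^dW\,dt).
\]
The character $\chi_h$ takes values in $\FF_p$, so $\mathcal C$ preserves $\F_h(z)$. Lemma \ref{lem p} at the generic point gives \eqref{Ad}, with a matrix over the algebraic closure of $\FF_p(z)$.

Multiply \eqref{Ad} by a high power of $\Pi(t,z^p)$ and compare the coefficients of the monomials in $t$. We get a system of linear equations for the rows of $A_d$, with coefficients in $\FF_p[S]$. By Lemma \ref{lem p}, it has rank $r$ at every point of $S_{\FF_p}$. Hence $A_d$ is unique and has entries in $\FF_p[S]$.
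\end{proof}

Let $e=d_0+d_1p+\dots+d_{s-1}p^{s-1}$ have admissible digits. Induction on $s$ gives
\begin{equation}\label{iter}
C^s(\Phi^eW)=A^{[s]}(z)\,W(t,z^{p^s}).
\end{equation}

\subsection{Relation of the matrices to \'etale cohomology}\label{sec3.2}

In Sections \ref{sec3.2} and \ref{sec3.3}, let $h$, $f$, $q$ be as in Theorem \ref{thm rat}. Put $N=q-1$ and $A=A^{[f]}$. We have $h=e/(1-q)$, where $e=d_0+\dots+d_{f-1}p^{f-1}$.

The {\it shifts} $h_s=d_s+d_{s+1}p+\cdots$ are given by the same formula with cyclically permuted digits. Hence they lie in $(-\delta,0)$. Also $h_s\equiv p^{f-s}h$ modulo $\Z$ for $0\leq s\leq f$. Therefore
\begin{equation}\label{orbit}
\text{each of }h,ph,\dots,p^{f-1}h\text{ is congruent modulo $\Z$ to a number in }(-\delta,0).
\end{equation}

\begin{lem}\label{lem AS}
Let $z$ be a point of $S$ over an algebraically closed field $F\supset\FF$. There is an isomorphism of $\FF_q$-vector spaces, functorial in $F$,
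\[
H^k_{\text{\rm\'et}}(\tX_z,\FF_q)_{-h}\ \cong\ \{y\in F^r\ |\ y=A(z)\,y^{(q)}\}.
\]
The dimension is at most $r$, with equality if and only if $A(z)$ is invertible.
\end{lem}

\begin{proof}
By the Artin--Schreier sequence, the left-hand side is the space of fixed vectors of the $q$-th power Frobenius map $\phi$ on $H^k(\tX_z,\OO_{\tX_z})_{-h}$. The latter space is Serre dual to $\F_h(z)$, and $\langle\phi\gamma,\omega\rangle=\langle\gamma,\mathcal C^f\omega\rangle^q$. By Lemma \ref{lem p}, the map
\[
\gamma\mapsto y=\langle\gamma,\Phi^hW\,dt\rangle
\]
identifies it with $F^r$. Since $h=e+qh$, formula \eqref{iter} gives
\[
\mathcal C^f(\Phi^hW\,dt)=A(z)^{(1/q)}\,\Phi^hW\,dt .
\]
Hence $\phi$ becomes the map $y\mapsto A(z)y^{(q)}$. The last assertion holds for every $q$-linear map over an algebraically closed field.
\end{proof}

\subsection{Good reduction of the monodromy}\label{sec3.3}

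We use the following results of $p$-adic Hodge theory.

\begin{thm}[{\cite{FM,Fa}, see \cite[Sections 1.2 and 2]{Wu}}]\label{thm FM}
Let $\mathcal X$ be smooth and proper over the ring of integers of a finite extension $E'$ of $\Q_p$, and let $\mathcal I$ be the inertia group of $E'$.
\begin{enumerate}
\item[(a)] The representation $H^k(\mathcal X_{\overline{E'}},\Q_p)$ is crystalline. Its de Rham module is functorially isomorphic to $H^k_{\rm dR}(\mathcal X_{E'})$ with the Hodge filtration.
\item[(b)] The specialization map $H^k(\mathcal X_\FF,\Q_p)\to H^k(\mathcal X_{\overline{E'}},\Q_p)^{\mathcal I}$ is an isomorphism.
\item[(c)] If all jumps of the Hodge filtration of a crystalline representation $\HH$ are nonnegative, then $\dim_{\Q_p}\HH^{\mathcal I}$ is the multiplicity of the slope $0$ in $D_{\rm cris}(\HH)$.
\end{enumerate}
\end{thm}

Let $\Z_q\subset\OO$ be the ring of Witt vectors of $\FF_q$, and put $E=\Z_q[1/p]$. The images of
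\[
H^k_c(\tU_z,E)_{-h}\to H^k(\tU_z,E)_{-h}
\]
form an \'etale local system $\PP$ on $S_E$. By Lemma \ref{lem C}, it has rank $r$, and the corresponding representation of $PB_n$ becomes $\mu_h$ after extension of scalars to $\C$. Let $\xi$ and $\eta$ be geometric generic points of $S_\FF$ and $S_\OO$, respectively.

\begin{prop}\label{prop good}
\begin{enumerate}
\item[(a)] The local system $\PP$ extends to $S_\OO$.
\item[(b)] The matrix $A(z)$ is invertible at every point of $S_\FF$.
\item[(c)] There is a $\pi_1(S_\OO)$-invariant $\Z_q$-lattice $T\subset\PP_\eta$ such that $T/pT$ is isomorphic, as a Galois module over $\FF(z)$, to the space of solutions of \eqref{Lang}.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1.} Let $b\in S(\FF)$. Lift it to a point over the ring of integers of a finite unramified extension $E'$ of $E$, and let $\tilde b$ be the corresponding geometric point of characteristic zero. Put
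\[
\HH=H^k(\tX_{\tilde b},E)_{-h}.
\]
Let $\HH'\subset\HH$ be the image of the compactly supported cohomology of $\tU_{\tilde b}$, and let $\HH''$ be the kernel of the surjection $\HH'\to\PP_{\tilde b}$.

View these spaces as Galois representations over $\Q_p$. They are crystalline. The $f$ embeddings of $E$ carry $\chi_{-h}$ to the characters $\chi_{-p^ih}$. So the Hodge numbers of $\HH$ are those of $\bigoplus_{i=0}^{f-1}H^k(\tX_{\tilde b},\C)_{-p^ih}$. The spaces $\HH'$ and $\HH''$ are cut out by restriction and Gysin maps between smooth projective varieties. Hence the Hodge numbers of $\PP_{\tilde b}$ are those of $\bigoplus_{i=0}^{f-1}P_{-p^ih}$.

By \eqref{orbit} and Lemma \ref{lem C}, the Hodge filtration of $\PP_{\tilde b}$ has its only jump at $0$. By weak admissibility, all slopes of $\PP_{\tilde b}$ are $0$. Theorem \ref{thm FM}(c) now gives $\dim_E\HH^{\mathcal I}\geq r$.

The whole $(0,k)$-part of $\HH$ occurs in $\PP_{\tilde b}$. So $\HH''$ and $\HH/\HH'$ have no jump at $0$, and therefore no inertia invariants. It follows that $\HH^{\mathcal I}$ lies in $\HH'$ and maps isomorphically onto $\PP_{\tilde b}$. By Theorem \ref{thm FM}(b), the map
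\begin{equation}\label{spb}
H^k(\tX_b,E)_{-h}\to H^k(\tU_{\tilde b},E)_{-h}
\end{equation}
is injective with image $\PP_{\tilde b}$.

{\it Step 2.} Regard $\tilde b$, $\xi$ and $\eta$ as points of the strict henselization of $S_\OO$ at $b$. The specialization map from the cohomology of $\tX_b$ to that of $\tX_\eta$ factors through the cohomology of $\tX_{\tilde b}$. It also factors through the cohomology of $\tX_\xi$. In characteristic zero all the cohomology sheaves involved are locally constant. So \eqref{spb} shows that the image of
\begin{equation}\label{spxi}
H^k(\tX_\xi,E)_{-h}\to H^k(\tU_\eta,E)_{-h}
\end{equation}
contains $\PP_\eta$.

The map \eqref{spxi} is equivariant for the decomposition group of the divisor $S_\FF\subset S_\OO$. The inertia subgroup acts trivially on the source, hence on $\PP_\eta$. Since $S_\OO$ is regular, purity of the branch locus gives (a).

{\it Step 3.} For $z=b$ or $z=\xi$, put $M_z=H^k(\tX_z,\Z_q)_{-h}$. The order of $\Gamma$ is prime to $p$, and the cohomology of $\tX_z$ with $p$-torsion coefficients vanishes above degree $k$. Hence
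\[
M_z/pM_z=H^k(\tX_z,\FF_q)_{-h}.
\]
By Lemma \ref{lem AS}, the module $M_z$ is generated by at most $r$ elements. By Steps 1 and 2, its rank is at least $r$. So $M_z$ is free of rank $r$. Since $b$ was arbitrary, Lemma \ref{lem AS} gives (b).

The map \eqref{spxi} now identifies $M_\xi$ with a lattice $T\subset\PP_\eta$. This lattice is invariant under the decomposition group. That group maps onto the Galois group of $\FF(z)$, and hence onto $\pi_1(S_\OO)$. Lemma \ref{lem AS} at the point $\xi$ gives (c).
\end{proof}

\subsection{Proof of Theorem \ref{thm red}}

We have $A_0=1$. For $d>0$, the matrix $A_d$ is invertible by Proposition \ref{prop good}(b), applied to $h=d/(1-p)$.

Let $h$ be any admissible $p$-adic integer. Fix $s$ and put $e=d_0+\dots+d_{s-1}p^{s-1}$. Put $F=\Pi^{cp^s}\Phi^e$, with $c$ so large that $F$, $FW$ and all $FR_{i,a}$ are polynomials in $t$. The derivatives of $\Pi^{cp^s}$ vanish modulo $p^s$, and $e\equiv h\pmod{p^s}$. Hence \eqref{coh} gives
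\[
\Big(\frac\partial{\partial z_i}-hH_i\Big)(FW)\equiv\sum_a\frac\partial{\partial t_a}(FR_{i,a})\pmod{p^s}.
\]
For $l=(l_1,\dots,l_k)$, let $I_l(z)$ be the coefficient of $\prod_at_a^{p^sl_a+p^s-1}$ in $FW$. The coefficient of this monomial on the right-hand side vanishes modulo $p^s$. So $I_l$ solves \eqref{KZ} modulo $p^s$. By \eqref{iter},
\begin{equation}\label{gen}
\sum_lI_l(z)\,t^l\equiv A^{[s]}(z)\,(\Pi^cW)(t,z^{p^s})\pmod p .
\end{equation}
For $s=1$ the $I_l$ are the $p$-hypergeometric solutions of \cite{SV2}, with master polynomial $F$. Since the coordinates of $W$ are linearly independent modulo $p$, formula \eqref{gen} proves the assertion about the columns of $A_d$.

Choose $r$ indices $l$ such that the coefficients of $t^l$ in $(\Pi^cW)(t,z^0)$ are linearly independent modulo $p$. Let $J_s(z)$ be the matrix with the corresponding columns $I_l$. Modulo $p$ we have $z^{p^s}=z^0+x^{p^s}$. By \eqref{gen}, the matrix $J_s(z^0)$ is invertible over $\Z_p$, and
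\[
J_s(z)J_s(z^0)^{-1}\equiv A^{[s]}(z)A^{[s]}(z^0)^{-1}\pmod{p,\ x_1^{p^s},\dots,x_n^{p^s}}.
\]
The left-hand side has entries in $\Z_p[[x]]$, equals $1$ at $z^0$, and solves \eqref{KZ} modulo $p^s$. The ring $\Z_p[[x]]$ is compact, so a subsequence of these matrices converges coefficientwise as $s\to\infty$. The limit is an exact solution equal to $1$ at $z^0$, that is, it is $Y_h$. Thus $Y_h$ is $p$-integral. The right-hand sides converge in $\FF_p[[x]]$, which gives \eqref{prod}. \qed

\medskip
Formula \eqref{prod} implies that
\begin{equation}\label{rec}
\bar Y_h(z)=A^{[s]}(z)\,\bar Y_{h_s}(z^{p^s})\,A^{[s]}(z^0)^{-1},\qquad h_s=d_s+d_{s+1}p+\cdots .
\end{equation}

\subsection{Proof of Theorem \ref{thm rat}}

Since $h_f=h$, formula \eqref{rec} reads
\[
\bar Y_h=A(z)\,\bar Y_h^{(q)}A(z^0)^{-1}.
\]
By Lang's theorem there is $g\in GL_r(\FF)$ with $g=A(z^0)g^{(q)}$. The columns of $\bar Y_hg$ are then linearly independent solutions of \eqref{Lang}, so they form an $\FF_q$-basis of the space of all solutions. The solutions are separable over $\FF(z)$, since the Jacobian matrix of \eqref{Lang} is the identity. Parts (i) and (ii) follow from Proposition \ref{prop good}, with the lattice $T\otimes\OO$.

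For a fixed braid, the characteristic polynomials of its images under $\mu_h$ and $\rho_{e^{\pi ih}}$ are entire functions of $h\in\C$. By Theorem \ref{thm KD} they coincide for all $h$. The Brauer--Nesbitt theorem gives the first assertion of (iii).

It remains to construct $\Delta$. Let $\mathcal A$ be the $\Z[v^{\pm1}]$-algebra of matrices generated by $\rho_v(PB_n)$. For real $v>0$, the finite-dimensional $U_v(\g)$-modules have invariant positive definite inner products, and the adjoint of a braiding is the braiding in the reverse order. So $\rho_v(PB_n)$ is closed under taking adjoints, and $\rho_v$ is semisimple. Taking $v$ transcendental, we see that $\mathcal A\otimes\Q(v)$ is a semisimple algebra over a field of characteristic zero. Hence it has a separability idempotent.

Choose a nonzero $\Delta\in\Z[v]$ such that this idempotent and its defining relations exist over $\Z[v^{\pm1},\Delta^{-1}]$. Then every specialization of $\mathcal A$ to a field in which $\Delta\neq0$ is semisimple.

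Suppose that $\Delta(\bar v)\neq0$, and put $v=e^{\pi ih}\in\OO$. Then $\rho_v$ is semisimple. The representation $\mu_h$ is unitary and has the same character, so the two are isomorphic. Thus $T\otimes\OO$ is an $\mathcal A$-module. The $\mathcal A\otimes\FF$-modules $T\otimes\FF$ and $\rho_{\bar v}$ are semisimple and have the same composition factors. Hence they are isomorphic. \qed

\section{KZ equations over $\FF_p$ with irrational parameter}\label{4}

For irrational $h$ there is no Kummer cover. We prove Theorem \ref{thm irr} by finding rational approximations of $h$ whose finite Galois groups lie in $G_h$ and become dense in it.

\subsection{Heights of rational lines}

A line $\LL\subset\FF(z)^m$ is spanned by a vector of polynomials without a common factor. Let $\Ht\LL$ be the maximum of their degrees. Substituting $z^p$ for $z$ multiplies the height by $p$. Over a given finite field there are only finitely many lines of bounded height.

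Let $\tau$ be a representation of $GL_r$. There are finitely many admissible digits. So there is a constant $c_\tau\geq1$ such that
\[
\Ht\big(\tau(A_d)^{-1}\LL\big)\leq\Ht\LL+c_\tau
\]
for all admissible $d$ and all lines $\LL$.

Let $h$ be admissible, and let $\Lambda$ be a line in $\tau$. Put $\Lambda_s=\tau(A^{[s]}(z^0))^{-1}\Lambda$, and let $\LL_s(z)$ be the line spanned by $\tau(\bar Y_{h_s}(z))\Lambda_s$. By \eqref{rec},
\begin{equation}\label{lines}
\LL_s(z)=\tau(A_{d_s}(z))\,\LL_{s+1}(z^p),\qquad \LL_s(z^0)=\Lambda_s .
\end{equation}
A rational function that is a quotient of power series in $x^p$ is a rational function of $z^p$. Hence $\Lambda$ is $h$-rational if and only if $\Lambda_s$ is $h_s$-rational. A subspace is $h$-rational if and only if its top exterior power is. Therefore
\begin{equation}\label{conj}
G_{h_s}=A^{[s]}(z^0)^{-1}\,G_h\,A^{[s]}(z^0).
\end{equation}
In particular, an admissible rational $h$ whose digits are only eventually periodic reduces to Theorem \ref{thm rat} or to $h=0$.

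\begin{lem}\label{lem ht}
If $\Lambda$ is $h$-rational, then $\Ht\LL_s\leq c_\tau$ for all large $s$. If the digits of $h$ are periodic, this holds for all $s$.
\end{lem}

\begin{proof}
By \eqref{lines}, we have $p\Ht\LL_{s+1}\leq\Ht\LL_s+c_\tau$. Hence $\Ht\LL_s\leq p^{-s}\Ht\LL_0+c_\tau/(p-1)$. If the digits have period $f$, then the sequence $\LL_s$ is periodic, because $A^{[f]}(z^0)\in GL_r(\FF_p)$ has finite order.
\end{proof}

\subsection{Approximation by rational parameters}

For a set $G$ of $r\times r$ matrices, let $\mathcal J_m(G)$ be the space of polynomials of degree at most $m$ in the matrix entries that vanish on $G$.

\begin{prop}\label{prop app}
Let $h$ be admissible and irrational. After replacing $h$ by one of its shifts, there are admissible rational numbers $h[j]\in(-1,0)$, converging $p$-adically to $h$, such that
\begin{enumerate}
\item[(a)] $G_{h[j]}\subset G_h$ for all $j$;
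\item[(b)] for every $m$, we have $\mathcal J_m(G_{h[j]})=\mathcal J_m(G_h)$ for all large $j$.
\end{enumerate}
\end{prop}

\begin{proof}
By the Noetherian property, $G_h$ is the stabilizer of finitely many $h$-rational subspaces. Take the tensor product of their top exterior powers. We see that $G_h$ is the stabilizer of one $h$-rational line $\Lambda$ in some $\tau$.

The pair $(\tau,\Lambda)$ is defined over a finite field, and all the lines $\LL_s$ are defined over the same field. By Lemma \ref{lem ht}, one line occurs infinitely often in the sequence $\LL_s$. Using \eqref{conj}, we replace $h$ by a shift so that $\LL_{f_j}=\LL_0$ for an infinite sequence $f_1<f_2<\cdots$. Let $h[j]$ be the $p$-adic integer obtained by repeating the block $d_0,\dots,d_{f_j-1}$. We discard the finitely many $j$ with $h[j]=0$. Then $h[j]\to h$, and $\bar Y_{h[j]}\to\bar Y_h$ in $\FF_p[[x]]$ by \eqref{rec}.

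(a) Fix $j$, and let $A_j^{[s]}$ denote the products in \eqref{prod} for $h[j]$. If $s$ is a multiple of $f_j$, then \eqref{lines} gives
\[
\LL_0(z)=\tau(A_j^{[s]}(z))\,\LL_0(z^{p^s}).
\]
At $z=z^0$ this shows that $\tau(A_j^{[s]}(z^0))$ preserves $\Lambda$. Hence, modulo $x_1^{p^s},\dots,x_n^{p^s}$, the line $\LL_0(z)$ coincides with $\tau\big(A_j^{[s]}(z)A_j^{[s]}(z^0)^{-1}\big)\Lambda$. Letting $s\to\infty$, we find that $\LL_0$ is spanned by $\tau(\bar Y_{h[j]})\Lambda$. So $\Lambda$ is $h[j]$-rational, and $G_{h[j]}\subset G_h$.

(b) Suppose that the equality fails for infinitely many $j$. The series $\bar Y_{h[j]}$ has coefficients in $\FF_p$. So the group $G_{h[j]}$ is stable under $\operatorname{Gal}(\FF/\FF_p)$, and $\mathcal J_m(G_{h[j]})$ is defined over $\FF_p$. Passing to a subsequence, we may assume that it is a fixed space $\mathcal J$, strictly larger than $\mathcal J_m(G_h)$.

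The group $GL_r$ acts by translations on the polynomials of degree at most $m$. Let $\Lambda'$ be the top exterior power of $\mathcal J$, viewed as a line in the corresponding exterior power $\tau'$ of this representation. It is invariant under $G_{h[j]}$, so it is $h[j]$-rational by Galois descent. The lines spanned by $\tau'(\bar Y_{h[j]})\Lambda'$ are defined over $\FF_p(z)$, and they have height at most $c_{\tau'}$ by Lemma \ref{lem ht}. Passing to a subsequence again, we may assume that they are all equal.

In the limit, $\tau'(\bar Y_h)\Lambda'$ spans the same line. Thus $\Lambda'$ is $h$-rational, and $G_h$ preserves $\mathcal J$. The polynomials of $\mathcal J$ vanish at the identity, so they vanish on $G_h$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm irr}}

By \eqref{conj}, we may replace $h$ by a shift and use Proposition \ref{prop app}. Let $\bar v_j$ be the reduction of $e^{\pi ih[j]}$. Since $h$ is irrational, we may assume that the numbers $h[j]$ are distinct. Reduction is injective on roots of unity of order prime to $p$, so the $\bar v_j$ are distinct too. Hence $\Delta(\bar v_j)\neq0$ for large $j$. By Theorem \ref{thm rat}, the group $\rho_{\bar v_j}(PB_n)$ is then conjugate to $G_{h[j]}\subset G_h$.

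Consider the closed subvariety
\[
\{(v,g)\ |\ g\,\rho_v(PB_n)\,g^{-1}\subset G_h\}\ \subset\ \mathbb G_m\times GL_r
\]
over $\FF$. Its projection to $\mathbb G_m$ has infinite image, so it is dominant. Hence there is $g\in GL_r(K)$ such that the Zariski closure $G'$ of $g\rho_v(PB_n)g^{-1}$ lies in $G_h(K)$.

The codimension of $\mathcal J_m(\rho_v(PB_n))$ is the rank of the matrix of values of the monomials of degree at most $m$ on the elements of $\rho_v(PB_n)$. This rank does not change under conjugation and cannot increase when $v$ is specialized. So, for large $j$,
\[
\operatorname{codim}\mathcal J_m(G')\geq\operatorname{codim}\mathcal J_m(G_{h[j]})=\operatorname{codim}\mathcal J_m(G_h).
\]
This holds for every $m$, and $G'\subset G_h(K)$. Hence the two groups have the same ideal, and $G'=G_h(K)$. \qed

\section{Conformal blocks over $\FF_p$}\label{5}

\noindent{\it Proof of Theorem \ref{thm cb}.}
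Put $h=-1/\ka_\ell$. All digits of $h$ equal $d=(p-1)/\ka_\ell$. Thus $f=1$, $E=\Q_p$, and every shift of $h$ equals $h$. The prime $p$ is odd, since $\ka_\ell\geq3$.

The dual bundle $B_\ell^*$ is a quotient of the trivial bundle with fiber $V$, and the equations \eqref{KZ} with parameter $h$ descend to it. Replace $V$ by $B_\ell^*$, the number $r$ by the rank of $B_\ell$, and $W$ by its image in $B_\ell^*$. By Theorem \ref{thm known}(b) and \eqref{coh}, the conclusion of Lemma \ref{lem C} holds for this $h$.

Steps 1 and 2 of the proof of Proposition \ref{prop good} use only this conclusion and the smoothness of $\tX$ for $N=p-1$. They do not use the assumption $p\geq p_0$. So $\PP$ extends to $S_\OO$. The dual of $\PP$ has the monodromy of the conformal blocks, which proves (i). If $p<n$, the homomorphism $\spe$ is defined using any base point in $S(\OO)$.

For all but finitely many $p$, the bundle $B_\ell$ extends to an invariant subbundle over $S_{\Z_{(p)}}$, and the chosen frame remains a frame near $z^0$. The proof of Lemma \ref{lem p}, applied to the single line bundle $\mathcal K_h$, shows that $B_\ell(z)\to\F_h(z)$ is an isomorphism in all large characteristics.

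Formula \eqref{Ad} then defines a homomorphism $A_d$ from the Frobenius pullback of $B_\ell^*$ to $B_\ell^*$. In a local frame it is a square matrix. The proofs of Lemma \ref{lem AS}, Proposition \ref{prop good}, Theorem \ref{thm red} and Theorem \ref{thm rat}(i),(ii) apply to this matrix without change. They give (ii) for the bundle $B_\ell^*$. Passing to $B_\ell$ replaces the fundamental solution by its inverse transpose and the lattice by its dual. \qed

\begin{thebibliography}{SGA1}

\bibitem[B]{B} P.\,Belkale, {\it Unitarity of the KZ/Hitchin connection on conformal blocks in genus 0 for arbitrary Lie algebras}, J. Math. Pures Appl. {\bf 98} (2012).

\bibitem[BBM]{BBM} P.\,Belkale, P.\,Brosnan, S.\,Mukhopadhyay, {\it Hyperplane arrangements and tensor product invariants}, arXiv:1611.01861.

\bibitem[BF]{BF} P.\,Belkale, N.\,Fakhruddin, {\it Conformal blocks in genus zero and the KZ connection}, arXiv:2302.00798.

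\bibitem[BFM]{BFM} P.\,Belkale, N.\,Fakhruddin, S.\,Mukhopadhyay, {\it Motivic factorisation of KZ local systems and deformations of representation and fusion rings}, arXiv:2309.16993.

\bibitem[CFV]{CFV} X.\,Caruso, F.\,F\"urnsinn, D.\,Vargas-Montoya, {\it Galois groups of reductions modulo $p$ of D-finite series}, arXiv:2504.09429.

\bibitem[De]{De} P.\,Deligne, {\it Th\'eorie de Hodge II, III}, Publ. Math. IHES {\bf 40} (1971), {\bf 44} (1974).

\bibitem[dS]{dS} J.P.\,dos Santos, {\it Fundamental group schemes for stratified sheaves}, J. Algebra {\bf 317} (2007).

\bibitem[Dr]{Dr} V.\,Drinfeld, {\it Quasi-Hopf algebras}, Leningrad Math. J. {\bf 1} (1990).

\bibitem[EM]{EM} H.\,Esnault, V.\,Mehta, {\it Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles}, Invent. Math. {\bf 181} (2010).

\bibitem[Fa]{Fa} G.\,Faltings, {\it Crystalline cohomology and $p$-adic Galois-representations}, in: Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.

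\bibitem[FSV]{FSV} B.\,Feigin, V.\,Schechtman, A.\,Varchenko, {\it On algebraic equations satisfied by hypergeometric correlators in WZW models. II}, Comm. Math. Phys. {\bf 170} (1995).

\bibitem[FM]{FM} J.-M.\,Fontaine, W.\,Messing, {\it $p$-adic periods and $p$-adic \'etale cohomology}, Contemp. Math. {\bf 67} (1987).

\bibitem[Ka]{Ka} N.\,Katz, {\it Une formule de congruence pour la fonction $\zeta$}, SGA 7 II, Exp. XXII, Lecture Notes in Math. {\bf 340}, 1973.

\bibitem[KZ]{KZ} V.\,Knizhnik, A.\,Zamolodchikov, {\it Current algebra and Wess--Zumino model in two dimensions}, Nucl. Phys. B {\bf 247} (1984).

\bibitem[Ko]{Ko} T.\,Kohno, {\it Monodromy representations of braid groups and Yang--Baxter equations}, Ann. Inst. Fourier {\bf 37} (1987).

\bibitem[LO]{LO} M.\,Lieblich, M.\,Olsson, {\it Generators and relations for the \'etale fundamental group}, Pure Appl. Math. Q. {\bf 6} (2010).

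\bibitem[Lo]{Lo} E.\,Looijenga, {\it A topological interpretation of the KZ system}, arXiv:1003.2033.

\bibitem[MP]{MP} B.H.\,Matzat, M.\,van der Put, {\it Iterative differential equations and the Abhyankar conjecture}, J. Reine Angew. Math. {\bf 557} (2003).

\bibitem[P]{P} M.\,van der Put, {\it Stratified bundles on curves and differential Galois groups in positive characteristic}, arXiv:1812.02965.

\bibitem[R]{R} T.R.\,Ramadas, {\it The ``Harder--Narasimhan trace'' and unitarity of the KZ/Hitchin connection: genus 0}, Ann. of Math. {\bf 169} (2009).

\bibitem[SV1]{SV1} V.\,Schechtman, A.\,Varchenko, {\it Arrangements of hyperplanes and Lie algebra homology}, Invent. Math. {\bf 106} (1991).

\bibitem[SV2]{SV2} V.\,Schechtman, A.\,Varchenko, {\it Solutions of KZ differential equations modulo $p$}, arXiv:1707.02615.

\bibitem[SGA1]{SGA1} A.\,Grothendieck, {\it Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. {\bf 224}, 1971.

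\bibitem[SlV]{SlV} A.\,Slinkin, A.\,Varchenko, {\it Hypergeometric integrals modulo $p$ and Hasse--Witt matrices}, arXiv:2001.06869.

\bibitem[V1]{V1} A.\,Varchenko, {\it Hyperelliptic integrals modulo $p$ and Cartier--Manin matrices}, arXiv:1806.03289.

\bibitem[V2]{V2} A.\,Varchenko, {\it Determinant of $\FF_p$-hypergeometric solutions under ample reduction}, arXiv:2010.11275.

\bibitem[V3]{V3} A.\,Varchenko, {\it Notes on solutions of KZ equations modulo $p^s$ and $p$-adic limit $s\to\infty$}, arXiv:2103.01725.

\bibitem[VV]{VV} A.\,Varchenko, V.\,Vologodsky, {\it Finding all solutions to the KZ equations in characteristic $p$}, arXiv:2405.05159.

\bibitem[Wu]{Wu} Y.-T.\,Wu, {\it On the $p$-adic local invariant cycle theorem}, arXiv:1511.08323.

\end{thebibliography}

\end{document}
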